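\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathbf M}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\vol}{\operatorname{vol}}

\title[Joint small ball probability and level repulsion]{Joint small ball probability and level repulsion for symmetric random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

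\begin{abstract}
Let $A_n$ be a real symmetric Wigner matrix with subGaussian entries. We prove that for every fixed $d$, all real $\lambda_1,\dots,\lambda_d$ and all $\delta_1,\dots,\delta_d\ge0$, the probability that $d$ eigenvalues with distinct indices lie within $\delta_1n^{-1/2},\dots,\delta_dn^{-1/2}$ of these locations is at most
\[
C\prod_{j}\delta_j\prod_{i<j}\min\{1,\sqrt n|\lambda_i-\lambda_j|+\delta_i+\delta_j\}+Ce^{-cn}.
\]
The entries may be discrete, and the locations need not be separated or lie in the bulk. The second product is the level repulsion of the GOE. As applications, we show that the smallest eigenvalue gap of a symmetric sign matrix is at least of order $n^{-1}$, and we bound the probability of a linear relation among any $d$ eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_n$ be an $n\times n$ symmetric matrix whose entries above the diagonal are i.i.d. subGaussian variables of mean $0$ and variance $1$. Its bulk eigenvalues are spaced at distance of order $n^{-1/2}$. We ask how likely it is that $d$ prescribed windows, possibly exponentially shorter than this spacing, each contain an eigenvalue.

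For one window at the origin, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} proved that $\P(\sigma_{\min}(A_n)\le\delta n^{-1/2})\le C\delta+e^{-cn}$. The question for several windows was taken up by Han \cite{Han1}, whose main theorem is the estimate
\begin{equation}\label{eq:han}
\P\big(\sigma_{\min}(A_n-\lambda_jI_n)\le\delta_jn^{-1/2},\ j=1,\dots,d\big)\le C\delta_1\cdots\delta_d+Ce^{-cn}.
\end{equation}
There the locations lie in the bulk, at mutual distance of order $\sqrt n$. The entries are assumed to have a bounded density, Gaussian Fourier decay and a finite log-Sobolev constant.

Later work has concerned $d=2$. The first version of \cite{Han2} treated discrete entries at two separated bulk locations and left $d\ge3$ open. Luh, O'Rourke and Shearer \cite{LOS} built on it to prove Vu's conjecture that the singular values of $A_n$ are distinct. The revised version of \cite{Han2} gives the bound $C\delta_1\delta_2+Ce^{-cn}$ for two eigenvalues with distinct indices near two arbitrary real points. This is the earlier result closest to ours.

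When the locations are close, a product bound misses level repulsion. For smooth entries, repulsion estimates with the right exponents go back to Erd\H os, Schlein and Yau \cite{ESY}. For general subGaussian entries, \cite{NTV,CJMS2} bound the probability that a given gap is below $\delta n^{-1/2}$ by roughly $\delta$, whereas the GOE value is $\delta^2$. Nguyen \cite{Ng} obtained an overcrowding exponent that is asymptotically right for a large number of eigenvalues.

In this paper we prove one estimate that gives both the product structure and the repulsion, for every $d$, all locations and every subGaussian law.

\subsection{Statement of the main estimate}
Let $\Gamma_B$ be the class of real random variables $\zeta$ with mean $0$, variance $1$ and $\sup_{p\ge1}p^{-1/2}(\E|\zeta|^p)^{1/p}\le B$. Throughout, $\zeta\in\Gamma_B$ and $A_n$ is symmetric with independent entries on and above the diagonal. The off-diagonal entries have the law of $\zeta$, and the diagonal entries that of $\bar\sigma\zeta$ for a fixed $\bar\sigma>0$. Its eigenvalues are $x_1\le\dots\le x_n$.

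\begin{theorem}\label{thm:main}
Fix $d\ge1$. There are $C,c>0$, depending only on $d,B,\bar\sigma$, with the following property. Given $\lambda_1,\dots,\lambda_d\in\R$ and $\delta_1,\dots,\delta_d\ge0$, let $\mathcal N$ be the number of tuples $(i_1,\dots,i_d)$ of distinct indices with $|x_{i_j}-\lambda_j|\le\delta_jn^{-1/2}$ for all $j$. Then
\begin{equation}\label{eq:main}
\P(\mathcal N\ge1)\le\E\mathcal N\le C\prod_{j=1}^d\delta_j\prod_{i<j}\min\{1,\sqrt n|\lambda_i-\lambda_j|+\delta_i+\delta_j\}+Ce^{-cn}.
\end{equation}
\end{theorem}

In \eqref{eq:han} some separation is needed, since one eigenvalue could otherwise serve two locations. Separation at the microscopic scale suffices.

\begin{corollary}
Estimate \eqref{eq:han} holds for every $\zeta\in\Gamma_B$ and all real $\lambda_j$ with $|\lambda_i-\lambda_j|\ge\Delta n^{-1/2}$ for $i\ne j$. The constant $C$ now also depends on $\Delta>0$.
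\end{corollary}

\begin{proof}
Discard the conditions with $\delta_j\ge\Delta/2$, at the cost of a constant factor. The remaining windows are disjoint, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
In the bulk scaling limit of the GOE, the $d$-point correlation function is at least $c\prod_{i<j}|t_i-t_j|$ on compact sets, for instance by the DLR equations \cite{DHLM}. So the repulsion factor in \eqref{eq:main} cannot be improved. For sign matrices an exponential error is also unavoidable, because $d+1$ rows can coincide. We do not prove a matching lower bound for general $\zeta$. Near the spectral edge \eqref{eq:main} holds, but it does not reflect the vanishing of the density.
\end{remark}

\subsection{Applications: overcrowding, small gaps and linear relations}

\begin{corollary}\label{cor:app}
Fix $d\ge2$. The following hold for all $\delta,\eps\ge0$.
\begin{enumerate}
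\item A given interval of length $\delta n^{-1/2}$ contains at least $d$ eigenvalues with probability at most $C\delta^{d(d+1)/2}+Ce^{-cn}$.
\item $\P(\min_i(x_{i+1}-x_i)\le\eps n^{-1})\le C\eps^2+Ce^{-cn}$.
\item Let $\max_j|a_j|=1$ and $b\in\R$. The probability that $|\sum_{j=1}^da_jx_{i_j}-b|\le\eps n^{1/2-d}$ for some distinct $i_1,\dots,i_d$ is at most $C\eps+Ce^{-cn}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is the case of equal windows. In (2) and (3) we may assume $\|A_n\|_\op\le C\sqrt n$. By monotonicity we may also assume $e^{-c'n}\le\eps\le1$, with $c'$ so small that the errors below sum to an exponentially small quantity. For (2), apply (1) with $d=2$ to $O(n^{3/2}/\eps)$ intervals of length $2\eps/n$. For (3), put $h=\eps n^{1/2-d}$ and cover the slab by $O((\sqrt n/h)^{d-1})$ cubes of side $h$. Each contributes $C(h\sqrt n)^d+Ce^{-cn}$.
\end{proof}

The scale $n^{-1}$ and the power $\eps^2$ in (2) are those of the GOE \cite{FTW}. This scale was known for smooth entries \cite{Bou}; see \cite{Zh} for complex Hermitian matrices whose entries have sufficiently many atoms. For sign matrices, \cite{CJMS2} gives the scale $n^{-3/2}$. Part (3) removes the smoothness, bulk and separation assumptions from the application in \cite{Han1}.

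\subsection{Proof techniques and main difficulties}
We remove $d$ rows and columns at once and condition on the remaining minor. There are three steps.

First, linear combinations of several eigenvectors and resolvent vectors must be shown to have no arithmetic structure. This is the obstacle for $d\ge3$ identified in \cite{Han1,Han2}. We work with an orthonormal basis of the whole almost invariant subspace that these vectors span. The framework is the inversion of randomness of Tikhomirov \cite{Ti}, in the form developed for symmetric matrices in \cite{CJMS1,CJMS2} and for pairs of vectors in \cite{Han2}. From \cite{CJMS1,CJMS2} we take the threshold scale, the comparison with a lazy block matrix (see also \cite{LYY}), the second moment, exponential tilting, and the use of a negative correlation inequality. We prove the version of that inequality that we need directly, and we use a greedy selection of rows instead of a net of singular vectors.

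Second, we show that boundedly many spectral coordinates of the removed columns behave, down to exponentially small scales, as if they had a bounded density. This remains true conditionally on the quadratic forms through which the other coordinates act.

Third, we bound the volume of the set of values of these coordinates that produce the required eigenvalues. This set is semialgebraic of bounded complexity, and we use the area formula in the spirit of \cite{YC}. The repulsion factor appears as a Jacobian.

\subsection{Notation and preliminary facts}
We write $\|\cdot\|$ for the Euclidean or Hilbert--Schmidt norm, and $\sigma_{\min}(W)=\min_{\|\theta\|=1}\|W\theta\|$. Constants $C,c>0$ may change from line to line. They depend only on $B,\bar\sigma$ and the parameters declared fixed. We always assume that $n$ is large, since small $n$ is absorbed by the last term of \eqref{eq:main}.

Fix $K\ge3$ with $\P(\|A_n\|_\op>K\sqrt n)\le Ce^{-n}$; see \cite[Section 4.4]{Ver}. The Hanson--Wright inequality \cite{RV2} says the following. If $X$ has independent centered coordinates with bounded subGaussian norms and $Q=\langle X,MX\rangle$, then
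\[
\P(|Q-\E Q|>t)\le2e^{-c\min(t^2/\|M\|^2,\,t/\|M\|_\op)},\qquad \E e^{\kappa(Q-\E Q)}\le Ce^{C\kappa^2\|M\|^2},
\]
the latter for $|\kappa|\le c/\|M\|_\op$.

Let $\tilde\zeta$ be the difference of two independent copies of $\zeta$. By the Paley--Zygmund and Markov inequalities we can fix $\beta\in(0,1/5]$ with $\P(1\le|\tilde\zeta|\le1/\beta)\ge2\beta$. Call $b\in\R^n$ \emph{good} if at least $\beta n$ of its coordinates have modulus in $[1,1/\beta]$. A vector of independent copies of $\tilde\zeta$ is good with probability at least $1-e^{-cn}$.

We use a symmetrization identity of a kind familiar from the study of quadratic forms; compare \cite{BG}.

\begin{fact}\label{fact:sym}
Let $X$ have independent coordinates, let $X'$ be an independent copy, and put $b=X-X'$. For any vector $t$ and symmetric matrix $M$,
\[
\big|\E e^{i\langle t,X\rangle+i\langle X,MX\rangle}\big|^2=\E\prod_e\cos\big(b_e\,(t+M(X+X'))_e\big).
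\]
\end{fact}

Indeed, the left side equals $\E e^{i\langle b,t+M(X+X')\rangle}$. Exchanging $X_e$ and $X'_e$ changes the sign of $b_e$ and preserves $X+X'$, so we may average over these signs.

\subsection{Plan of the paper}
Section \ref{sec:structure} treats arithmetic structure, and Section \ref{sec:spacing} collects estimates on the spectrum of the minor. Sections \ref{sec:quadratic} and \ref{sec:volume} carry out the second and third steps. Section \ref{sec:proof} proves Theorem \ref{thm:main}.

\section{Arithmetic structure of almost invariant subspaces}\label{sec:structure}

In this section $H=n^{-1/2}A_n$, the integer $k$ is fixed, and $F\subset\R^n$ is a deterministic subspace of dimension at most $k$. All estimates are uniform in $F$.

\begin{definition}\label{def:adm}
A subspace is \emph{$(F,k)$-admissible} if it is the column space of an $n\times r$ matrix $V$, with $r\le k$, such that the columns of $HV-VT$ lie in $F$ for some real $r\times r$ matrix $T$ of spectral radius at most $2K$. We do not require $V$ to have full rank.
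\end{definition}

For example, if $\|H\|_\op\le K$, then any span of at most $k$ eigenvectors is admissible. The goal of this section is the following theorem.

\begin{theorem}\label{thm:structure}
There are $\alpha,c>0$ such that for every good $b\in\R^n$ the following holds with probability at least $1-Ce^{-cn}$. Every vector $u$ with $\|u\|\le e^{cn}$ that lies in an $(F,k)$-admissible subspace satisfies
\[
\prod_{i=1}^n|\cos(b_iu_i)|\le\exp\big(-\alpha\min(\|u\|^2,n)\big).
\]
\end{theorem}

\subsection{Incompressibility}
Call $U\in\R^{n\times r}$ \emph{$\rho$-spread} if $\|U\|_\op\le2$ and, for every unit $\theta\in\R^r$, at least $\rho n$ coordinates of $U\theta$ have modulus at least $\rho n^{-1/2}$.

\begin{lemma}\label{lem:poly}
There is $a>0$ such that, with probability at least $1-Ce^{-cn}$, we have $\|H\|_\op\le K$ and
\[
\Big\|\sum_{j=0}^kH^jy_j\Big\|\ge a\max_j\|y_j\|\quad\text{whenever } y_0,\dots,y_k\in F+\R^S,\ S\subset[n],\ |S|\le an.
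\]
\end{lemma}

\begin{proof}
First let the $y_j$ be arbitrary deterministic vectors with $\max_j\|y_j\|=1$. We show by induction on $k$ that, for some $a_k\in(0,1/2]$,
\begin{equation}\label{eq:poly}
\P\Big(\|H\|_\op\le K,\ \Big\|\sum_jH^jy_j\Big\|\le a_k\Big)\le Ce^{-cn}.
\end{equation}
The case $k=0$ is trivial. If $\|y_k\|\le a_{k-1}/(2K^k)$, we discard the last term and use the induction hypothesis.

Otherwise split $[n]$ into sets $I_0,\dots,I_k$ of size at least $\lfloor n/(k+1)\rfloor$, numbered so that $y=(y_k)_{I_0}$ has norm at least $c$. Let $H_l$ be the $I_l\times I_{l-1}$ block of $H$, and condition on all entries outside these blocks and their transposes. Write $\Phi(H_1,\dots,H_k)$ for the restriction of $\sum_jH^jy_j$ to $I_k$. Take independent copies $H_l^0,H_l^1$ of each block. As in \cite{CTV}, $k$ applications of Cauchy--Schwarz give
\[
\P(\|\Phi\|\le t)^{2^k}\le\P\Big(\Big\|\sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}\Phi(H_1^{\omega_1},\dots,H_k^{\omega_k})\Big\|\le2^kt\Big).
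\]
Expand $\Phi$ into products of blocks. The alternating sum kills every product that misses some $H_l$. The only product of length at most $k$ that involves every $H_l$ and has rows in $I_k$ is $H_k\cdots H_1$. So the sum equals $(H_k^0-H_k^1)\cdots(H_1^0-H_1^1)y$. Applying Hanson--Wright to one factor at a time, we see that its norm is at least $c$ with probability $1-Ce^{-cn}$. This proves \eqref{eq:poly}.

For each $S$, the normalized tuples in $(F+\R^S)^{k+1}$ have a net of mesh $a_k/(2(k+1)K^k)$ and size at most $C^{k+|S|}$. A union bound over these nets and over $|S|=\lfloor an\rfloor$ finishes the proof when $a$ is small.
\end{proof}

\begin{lemma}\label{lem:spread}
There is $\rho>0$ such that, on the event of Lemma \ref{lem:poly}, every orthonormal basis $U$ of an $(F,k)$-admissible subspace is $\rho$-spread and satisfies
\begin{equation}\label{eq:invariant}
HU=UT'+R\quad\text{for some }T',R\text{ with }\|T'\|+\|R\|\le C\text{ and the columns of $R$ in $F$}.
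\end{equation}
\end{lemma}

\begin{proof}
Take $V,T,r$ as in Definition \ref{def:adm}, put $R_0=HV-VT$, and let $u=Vx$ be a unit vector. We have $H^jV-VT^j=\sum_{l<j}H^lR_0T^{j-1-l}$. If $q$ is the characteristic polynomial of $T$, the Cayley--Hamilton theorem therefore gives
\[
q(H)u=\sum_{l<r}H^lf_l,\qquad f_l\in F,\quad f_{r-1}=R_0x.
\]
Since $\|q(H)\|_\op\le(3K)^k$, Lemma \ref{lem:poly} yields $\|R_0x\|\le C$. Both terms of $Hu=VTx+R_0x$ are thus bounded, which proves \eqref{eq:invariant}.

Suppose fewer than $\rho n$ coordinates of $u$ have modulus at least $\rho n^{-1/2}$. Then $u$ is within $\rho$ of a vector $s$ supported on those coordinates, and $\|q(H)s-\sum_{l<r}H^lf_l\|\le(3K)^k\rho$. The coefficient of $H^r$ in this expression is $s$, and $\|s\|\ge1/2$. For small $\rho$ this contradicts Lemma \ref{lem:poly}.
\end{proof}

\subsection{Two Gaussian measure estimates}
Fix $r\le k$, and let $\gamma$ be the law of an $n\times r$ matrix with independent $N(0,1/n)$ entries.

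\begin{lemma}\label{lem:gauss}
For every $\Lambda\ge1$ there is $\alpha\in(0,1)$ with the following property. Let $b$ be good, with all its nonzero coordinates of modulus in $[1,1/\beta]$. Then, outside a set of $\gamma$-measure $e^{-\Lambda n}$, every $U$ with $\|U\|_\op\le2$ satisfies
\begin{equation}\label{eq:unstructured}
\Psi_U(\theta):=\sum_i\sin^2(b_i(U\theta)_i)\ge\alpha\min(\|\theta\|^2,n)\quad\text{for all }\|\theta\|\le e^n.
\end{equation}
\end{lemma}

\begin{proof}
For $\|\theta\|\le\beta/2$ all the arguments lie in $[-1,1]$, where $t^2/2\le\sin^2t\le t^2$. Also, $\Psi_U^{1/2}$ is $(2/\beta)$-Lipschitz. Hence, if \eqref{eq:unstructured} fails, then $\Psi_U(\theta)\le3\alpha\min(\|\theta\|^2,n)$ at some point of a fixed $n^{-1}$-net of $\{\beta/2\le\|\theta\|\le e^n\}$.

Fix a point of the net and put $s=\min(\|\theta\|n^{-1/2},1)$. The variables $b_i(U\theta)_i$ with $b_i\ne0$ are independent Gaussians of standard deviation at least $s$, so their densities modulo $\pi$ are at most $C/s$. At least $\beta n/2$ of them must have $\sin^2\le6\alpha s^2/\beta$, and each does so with probability at most $C\sqrt\alpha$. The exceptional measure is thus at most $(3ne^n)^r2^n(C\sqrt\alpha)^{\beta n/2}$, which suffices for small $\alpha$.
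\end{proof}

Define $\mathcal L(U,\eps)=\sup_Z\P(\|HU-Z\|\le\eps,\ \|H\|_\op\le K)$.

\begin{proposition}\label{prop:second}
Fix $\rho>0$. There is $C_0$ with the following property. For every $\Lambda\ge1$ there is $c_\Lambda\in(0,1/2]$ such that, for large $n$, all $\eps\in[e^{-c_\Lambda n},1]$ and all $t>0$,
\[
\gamma\{U:\ U\text{ is $\rho$-spread},\ \mathcal L(U,\eps)\ge t\eps^{rn}\}\le C_0^nt^{-2}+e^{-\Lambda n}.
\]
\end{proposition}

\begin{proof}
In this proof $C$ and $c$ do not depend on $\Lambda$.

\emph{Step 1: choosing a block.} At most $\rho n/2$ rows of a $\rho$-spread $U$ are longer than $Cn^{-1/2}$. For each $\theta$ in a fine net of the unit sphere, choose $\lceil\rho'n\rceil$ of the other rows with $|\langle U_i,\theta\rangle|\ge\rho n^{-1/2}$. If $\rho'$ is a small constant, all chosen rows fit in a set $J$ of size $n_1=\lfloor n/4\rfloor$. Then for every unit $\theta$, at least $\rho'n$ rows of $X=U_J$ satisfy $\rho'\le\sqrt n|\langle X_i,\theta\rangle|\le1/\rho'$.

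Apply Lemma \ref{lem:gauss} with $\Lambda+1$ and $b=\mathbf 1_J$, for all $J$. After discarding a set of measure $e^{-\Lambda n}$, we may assume \eqref{eq:unstructured}. Put $\alpha_1=\alpha\rho'^2/2$. Use the choice of $J$ when $\|\theta\|\le\rho'\sqrt n$, and \eqref{eq:unstructured} otherwise. This gives
\begin{equation}\label{eq:robust}
\sum_{i\in I}\sin^2\langle X_i,\theta\rangle\ge\min(c\|\theta\|^2,\alpha_1n)\quad\text{if } I\subset J,\ |J\setminus I|\le\alpha_1n,\ \|\theta\|\le e^n.
\end{equation}
Fix $J$ and an $X$ satisfying \eqref{eq:robust}, and let $Y=U_{J^c}$ be Gaussian. By Markov's inequality and a union bound over $J$, it suffices to prove
\begin{equation}\label{eq:secondgoal}
\E_Y\mathcal L(U,\eps)^2\le C^n\eps^{2rn}.
\end{equation}

\emph{Step 2: comparison with a lazy matrix.} Put $\nu=2^{-9}$. Let $\tau'$ and $\tau''$ be independent, equal to a copy of $\tilde\zeta$ with probability $1/4$ and $\nu$ respectively, and zero otherwise. Set $\tau=\tau'+\tau''$. With $s=1-|\phi_\zeta|^2$, the characteristic functions satisfy
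\[
\phi_\tau=(1-s/4)(1-\nu s)\ge1-s/2\ge|\phi_\zeta|.
\]
For a standard Gaussian $n\times r$ matrix $G$ with rows $G_i$, we get
\begin{align*}
e^{-n/2}\mathcal L(U,\eps)\le\sup_Z\E e^{-\|A_nU-Z\|^2/2\eps^2}
&\le\E_G\prod_{i\notin J,\,j\in J}\phi_\tau\Big(\frac{\langle G_i,U_j\rangle+\langle G_j,U_i\rangle}\eps\Big)\\
&=\E e^{-(\|M_1X\|^2+\|M_1^TY\|^2)/2\eps^2},
\end{align*}
where $M_1$ is an $(n-n_1)\times n_1$ matrix of independent copies of $\tau$. Square this using an independent copy $M_2$, and integrate over $Y$. Put $M=(M_1\ M_2)$, $\hat X=\operatorname{diag}(X,X)$ and $w(x)=e^{-\|\hat X^Tx\|^2/2\eps^2}$. Then
\begin{equation}\label{eq:det}
\E_Y\mathcal L(U,\eps)^2\le e^n\,\E\Big[\det\Big(I+\frac{MM^T}{n\eps^2}\Big)^{-r/2}\prod_{\text{rows }x\text{ of }M}w(x)\Big].
\end{equation}

\emph{Step 3: one row.} From now on $\tau,\tau',\tau''$ denote vectors in $\R^{2n_1}$ with independent coordinates of the above laws. We claim that for every orthogonal projection $P$ of rank $j\ge0$,
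\begin{equation}\label{eq:row}
\E\big[w(\tau);\ \|P\tau\|^2\le j/16\big]\le C\eps^{2r}e^{-cj}.
\end{equation}
We first show that, for all $x,u\in\R^{2n_1}$,
\begin{equation}\label{eq:tilt}
\E\big[w(x+\tau'')e^{\langle u,\tau''\rangle}\big]\le C\eps^{2r}e^{\nu\|u\|^2}\,\E e^{\langle u,\tau''\rangle}.
\end{equation}
If $\|u\|^2>\alpha_1n$, this follows from $w\le1$ once $c_\Lambda$ is small. Otherwise, tilt the law of $\tau''$ by $e^{\langle u,\tau''\rangle}$. The coordinates stay independent, and all but $\alpha_1n$ of them have $|u_i|\le1$. For such a coordinate the tilted law has an atom of mass at least $c$ at zero, and it dominates $c$ times the law of $\tilde\zeta$ on $\{1\le|\tilde\zeta|\le1/\beta\}$. Its characteristic function therefore obeys
\[
|\phi_i(t)|\le\exp\big(-c\,\E[\sin^2(\tilde\zeta t/2);\ 1\le|\tilde\zeta|\le1/\beta]\big).
\]
Apply \eqref{eq:robust} to the longer half of $\theta\in\R^r\times\R^r$. For $\|\theta\|\le\beta e^n$, the tilted characteristic function at $\hat X\theta$ has modulus at most $e^{-c\|\theta\|^2}+e^{-c\alpha_1n}$. Now $w(x)=\E_ge^{i\langle\hat Xg,x\rangle/\eps}$ for a standard Gaussian $g\in\R^{2r}$. So the tilted mean of $w(x+\tau'')$ is at most
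\[
C\eps^{2r}+e^{-c\alpha_1n}+\P(\|g\|>\beta\eps e^n),
\]
and this is at most $C\eps^{2r}$ for small $c_\Lambda$. This proves \eqref{eq:tilt}.

Take $u=\sqrt\kappa Pg$ in \eqref{eq:tilt}, where $g$ is now standard Gaussian in $\R^{2n_1}$ and $\kappa$ is a small constant. Average over $g$, and use Hanson--Wright together with $\E\|P\tau''\|^2=2\nu j$:
\[
\E\big[w(x+\tau'')e^{\kappa\|P\tau''\|^2/2}\big]\le C\eps^{2r}e^{2\nu\kappa j}\,\E e^{\kappa\|P\tau''\|^2}\le C\eps^{2r}e^{4\nu\kappa j+C\kappa^2j}\le C\eps^{2r}e^{\kappa j/64}.
\]
With $x=\tau'$ this gives $\E[w(\tau);\|P\tau''\|^2\ge j/16]\le C\eps^{2r}e^{-\kappa j/64}$. Next, $\E\|P\tau'\|^2=j/2$. So Hanson--Wright and \eqref{eq:tilt} with $u=0$ give $\E[w(\tau);\|P\tau'\|^2\le j/4]\le C\eps^{2r}e^{-cj}$. These two events cover the event in \eqref{eq:row}, and the claim follows.

\emph{Step 4: greedy selection.} Reveal the rows of $M$ in order. If the rows accepted so far span a space of codimension $j$, accept the next row when its squared distance to that space exceeds $j/16$. Let $\ell$ be the final codimension. The determinant in \eqref{eq:det} is at least the principal minor of $MM^T/(n\eps^2)$ on the accepted rows. Hence it is at least
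\[
\prod_{j=\ell+1}^{2n_1}\frac j{16n\eps^2}\ge C^{-n}\eps^{-2(2n_1-\ell)}.
\]
At least $n-3n_1\ge n/4$ rows are rejected, each at a codimension of at least $\ell$. Fix one of the at most $2^n$ acceptance patterns and integrate the rows in reverse order. Use \eqref{eq:row} for rejected rows, and its case $j=0$ for accepted rows. The pattern contributes to \eqref{eq:det} at most
\[
C^n\eps^{r(2n_1-\ell)}\eps^{2r(n-n_1)}e^{-c\ell n/4}=C^n\eps^{2rn}(\eps^{-r}e^{-cn/4})^\ell.
\]
For small $c_\Lambda$ the last factor is at most one. This proves \eqref{eq:secondgoal}.
\end{proof}

\subsection{The threshold argument}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We may fix the dimension $r\le k$ of the subspace. Take $\rho$ from Lemma \ref{lem:spread}. For a set $\mathcal U$ of $\rho$-spread orthonormal $r$-frames, let $p(\mathcal U)$ be the probability that $\|H\|_\op\le K$ and some $U\in\mathcal U$ satisfies \eqref{eq:invariant}. Write $\mathcal U^{+t}$ for the $t$-neighborhood of $\mathcal U$. For a small constant $\kappa$ and $e^{-n}\le\eps\le1$,
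\begin{equation}\label{eq:cover}
p(\mathcal U)\le C^n\gamma(\mathcal U^{+\kappa\eps})\sup_{U\in\mathcal U}D_\eps(U),\qquad D_\eps(U):=\eps^{-rn}\mathcal L(U,\eps).
\end{equation}
To see this, take a maximal $\kappa\eps$-separated subset of $\mathcal U$. The balls of radius $\kappa\eps/2$ around its points are disjoint, and each has $\gamma$-measure at least $(c\eps)^{rn}$. The pairs $(T',R)$ have a $\kappa\eps$-net of size $(C/\eps)^{2k^2}\le C^n$. Replacing $U,T',R$ by net points changes $HU-UT'-R$ by at most $\eps$, so a union bound gives \eqref{eq:cover}.

We also require $\kappa\le\min(\rho^2/4,1/K)$. Then every $U'$ within $\kappa\eps$ of $U\in\mathcal U$ is $\rho/2$-spread and has $\mathcal L(U',2\eps)\ge\mathcal L(U,\eps)$.

Let $\Lambda$ be large, and use Proposition \ref{prop:second} with parameters $\rho/2$ and $2\Lambda$. Put $c_0=c_{2\Lambda}/2$, and choose a power of two $\eps_0\in[e^{-2c_0n},e^{-c_0n}]$. For dyadic $\eps\in[\eps_0,1/2]$, let $\mathcal U_\eps$ consist of the $\rho$-spread orthonormal frames with $e^{\Lambda n}<D_\eps(U)\le2^{rn}e^{\Lambda n}$. Since $D_1\le1$ and $D_\eps\le2^{rn}D_{2\eps}$, these sets cover all such frames with $D_{\eps_0}>e^{\Lambda n}$. The proposition gives $\gamma(\mathcal U_\eps^{+\kappa\eps})\le C^ne^{-2\Lambda n}$. Hence $p(\mathcal U_\eps)\le C^ne^{-\Lambda n}$, with $C$ independent of $\Lambda$. We fix $\Lambda$ so that the sum over $\eps$ is at most $e^{-n}$.

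It remains to treat frames with $D_{\eps_0}\le e^{\Lambda n}$. Set to zero the coordinates of $b$ whose modulus is not in $[1,1/\beta]$; this only increases the product of cosines. Let $\alpha_0$ be given by Lemma \ref{lem:gauss} for a large parameter $\Lambda_0$. Let $\mathcal U$ consist of the remaining frames for which
\[
\Psi_U(\theta)<\tfrac14\alpha_0\min(\|\theta\|^2,n)\quad\text{for some }\|\theta\|\le e^{c_0n/2}.
\]
Moving $U$ by $\eps_0$ changes $\Psi_U(\theta)^{1/2}$ by at most $\eps_0\|\theta\|/\beta$. So every matrix in $\mathcal U^{+\eps_0}$ violates \eqref{eq:unstructured} with constant $\alpha_0$. By \eqref{eq:cover}, $p(\mathcal U)\le C^ne^{(\Lambda-\Lambda_0)n}\le e^{-n}$ for large $\Lambda_0$. The theorem follows, with $\alpha=\alpha_0/8$, from Lemma \ref{lem:spread} and $|\cos t|\le e^{-(\sin^2t)/2}$.
\end{proof}

\section{Eigenvalue spacing and counting estimates}\label{sec:spacing}

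From now on $d$ is fixed and we use microscopic units. Let $\mu_a$ be the eigenvalues of $\sqrt nA_n$, with orthonormal eigenvectors $v_a$, and put $\gap(A_n)=\min_{a\ne b}|\mu_a-\mu_b|$. Fix deterministic $E_1,\dots,E_d\in[-2Kn,2Kn]$; all estimates are uniform in them. Put $\Delta_a=\min_j|\mu_a-E_j|$, and label the eigenvalues so that $\Delta_1\le\dots\le\Delta_n$.

\subsection{Two a priori bounds}
The first lemma follows the interlacing argument of \cite{NTV,CJMS2}, and the second the resolvent argument of \cite{ESY}.

\begin{lemma}\label{lem:gap}
For all $s\ge0$ we have $\P(\gap(A_n)\le s)\le Cn^2s+Ce^{-cn}$.
\end{lemma}

\begin{proof}
We may assume $s\ge e^{-cn}$. Suppose two eigenvalues of $A_n$ are within $sn^{-1/2}$. Let $u$ be a unit eigenvector for one of them, and choose $p$ with $|u_p|\ge n^{-1/2}$. By interlacing, the minor without row and column $p$ has an eigenvalue between the two. Let $v$ be a corresponding member of a chosen orthonormal eigenbasis of the minor, and let $X$ be the removed column. The eigenvector equation gives $|u_p\langle v,X\rangle|\le sn^{-1/2}$, so $|\langle v,X\rangle|\le s$.

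Fix $p$ and the index of $v$. For $|t|\le e^{cn}$, Fact \ref{fact:sym} and Theorem \ref{thm:structure} give $\E|\E_Xe^{it\langle v,X\rangle}|^2\le e^{-\alpha t^2}+Ce^{-cn}$. Esseen's inequality then bounds the probability of $|\langle v,X\rangle|\le s$ by $Cs+Ce^{-cn}$. Sum over the at most $n^2$ choices.
\end{proof}

\begin{lemma}\label{lem:crowd}
The variable $L=1+\max_aa/(1+\Delta_a)$ satisfies $\E L^p\le C_p$ for every $p\ge1$.
\end{lemma}

\begin{proof}
Let $I$ be an interval with center $E$ and length $R\ge1$. We claim that, for a large constant $C_1$ and integers $C_1R\le\ell\le n$, it contains at least $\ell$ of the $\mu_a$ with probability at most $Ce^{-c\ell}$.

For $p\in[n]$, consider the minor of $\sqrt nA_n$ without row and column $p$. Let $S_p$ be the squared norm of the projection of the removed column of $A_n$ onto the spectral subspace of this minor for $I$. The Schur complement formula gives
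\[
\sum_{\mu_a\in I}v_a(p)^2\le2R\,\big|(\sqrt nA_n-E-iR)^{-1}_{pp}\big|\le\frac{4R^2}{nS_p}.
\]
Call $p$ bad if that subspace has dimension at least $\ell-1$ and $S_p\le\ell/4$. By Hanson--Wright, Markov's inequality and Lemma \ref{lem:spread}, with probability $1-Ce^{-c\ell}$ there are fewer than $\rho n/2$ bad indices and every $v_a$ is $\rho$-spread. If $I$ then contained $\ell$ eigenvalues, interlacing and a sum over the other indices would give $\ell\rho^3/2\le16R^2/\ell$. This is false for large $C_1$, which proves the claim.

If $L>1+t$, then for some $a>t$ one of the intervals $[E_j-a/t,E_j+a/t]$ contains at least $a/d$ eigenvalues. For $t\ge2dC_1$ this has probability at most $C\sum_{a>t}e^{-ca}$.
\end{proof}

\subsection{Rational functions on the spectrum}
We use the following consequence of the local semicircle law and rigidity of Erd\H os, Yau and Yin \cite[Theorems 2.1 and 2.2]{EYY}, applied to $A_n/\sqrt{n-1+\bar\sigma^2}$.

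\begin{theorem}\label{thm:EYY}
For every fixed $D>0$, with probability at least $1-Cn^{-D}$, we have $\|v_a\|_\infty\le n^{-0.49}$ and $|\mu_a|\le2n+n^{1/2}$ for all $a$, and for every interval $I$,
\[
\Big|\#\{a:\mu_a\in I\}-\frac1{2\pi}\int_I\sqrt{(4-x^2/n^2)_+}\,dx\Big|\le n^{0.01}.
\]
\end{theorem}

Take $D=2(2d^2+d+1)$. Let $\mathcal R$ be the event that these conclusions hold and $\gap(A_n)\ge n^{-D-2}$. Then $\P(\mathcal R^c)\le Cn^{-D}$. We speak of the \emph{regular case} when $\mathcal R$ holds and $|E_j|\le2n+n^{2/3}$ for all $j$.

Suppose $\gap(A_n)>0$. A \emph{near set} is a set $N\subset[n]$ that contains, for each $j$, the index of an eigenvalue nearest to $E_j$. Thus $\Delta_a\ge\gap(A_n)/2$ for $a\notin N$. Define
\[
\mathcal F=\Big\{\frac{P(x)}{\prod_j(x-E_j)^2}:\deg P<2d\Big\},\quad f_N=\sum_{a\notin N}f(\mu_a)v_av_a^T,\quad\|f\|_N^2=\sum_{a\notin N}f(\mu_a)^2.
\]
If $|N|\le n-2d$, then $\|\cdot\|_N$ is a Euclidean norm on the $2d$-dimensional space $\mathcal F$. Put $m=d^2(d+1)$ and $\eta=1/(400m)$. We call a near set $N$ \emph{flat} if we are in the regular case and every $f\in\mathcal F$ satisfies
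\begin{equation}\label{eq:flat}
\sum_{a\notin N}|f(\mu_a)|\le n^{0.43}\|f\|_N,\qquad\|f\|_{N\cup S}\ge n^{-\eta}\|f\|_N\quad\text{whenever }|S|\le8m.
\end{equation}

\begin{lemma}\label{lem:flat}
There is $k=k(d)\ge2d+1$ such that, in the regular case, every near set $N_0$ with $|N_0|\le2d+1$ lies in a flat near set of size at most $k$.
\end{lemma}

\begin{proof}
Let $N\supset N_0$ with $|N|\le n^{1/4}$, let $f\in\mathcal F$, and put $s=n^{2/3}$. Let $e_1,\dots,e_{2d}$ list each $E_j$ twice. Choose $2d$ intervals of length $s$ in $[-2n,2n]$, at mutual distance at least $s$, the $l$-th within $Cs$ of $e_l$. Each contains at least $cn^{1/2}$ eigenvalues with index outside $N$. So the $l$-th contains one, $t_l$, with $|f(t_l)|\le Cn^{-1/4}\|f\|_N$. Lagrange interpolation of the numerator gives
\[
f(x)=\sum_lf(t_l)\frac{t_l-e_l}{x-e_l}\prod_{h\ne l}\Big(\frac{x-t_h}{x-e_h}\cdot\frac{t_l-e_h}{t_l-t_h}\Big).
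\]
Hence, for $a\notin N_0$,
\begin{equation}\label{eq:interp}
|f(\mu_a)|\le Cn^{-1/4}\|f\|_N\,\frac s{\Delta_a}\Big(1+\frac s{\Delta_a}\Big)^{2d-1}.
\end{equation}

For $t\ge s$, at most $Ct$ indices have $\Delta_a\le t$. Use Cauchy--Schwarz on $\{\Delta_a\le s\}$, and sum \eqref{eq:interp} dyadically over the rest. This bounds $\sum_{a\notin N}|f(\mu_a)|$ by $C(n^{1/3}+n^{5/12}\log n)\|f\|_N$. So the first condition in \eqref{eq:flat} holds for every such $N$.

For $a\notin N_0$ we have $\Delta_a\ge n^{-D-2}/2$, so \eqref{eq:interp} also gives $\|f\|_{N_0}\le n^{C_2}\|f\|_N$ with $C_2=C_2(d)$. Let $G(N)$ be the Gram determinant of $\|\cdot\|_N$ in a fixed basis of $\mathcal F$. Then $G(N)\ge n^{-4dC_2}G(N_0)$. Start from $N_0$, and replace $N$ by $N\cup S$ whenever the second condition in \eqref{eq:flat} fails. The quadratic form decreases, and in some direction it is multiplied by less than $n^{-2\eta}$. So $G$ is multiplied by less than $n^{-2\eta}$, and the procedure stops within $2dC_2/\eta$ steps.
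\end{proof}

\section{Joint small ball probability of linear and quadratic forms}\label{sec:quadratic}

Fix $k$ as in Lemma \ref{lem:flat}. Let $X$ be an $n\times d$ matrix of independent copies of $\zeta$, independent of $A_n$, and put $\xi_a=X^Tv_a\in\R^d$. Suppose $\gap(A_n)>0$, and let $N$ be a near set with $|N|\le k$ that does not depend on $X$. Choose a basis $h_1,\dots,h_{2d}$ of $\mathcal F$ that is orthonormal for $\|\cdot\|_N$, and define
\[
\Xi(X)=(\xi_a^T)_{a\in N}\in\R^{N\times d},\qquad y(X)=\Big(\sum_{a\notin N}h_l(\mu_a)(\xi_{ap}\xi_{aq}-\mathbf 1_{p=q})\Big)_{l\le2d,\ p\le q}\in\R^m.
\]
Let $(\Xi',y')$ be $(\Xi,y)$ plus $\sigma$ times an independent standard Gaussian vector. Put $\omega_N=1$ if $N$ is flat, and $\omega_N=n^{d|N|+1}$ otherwise. This section proves that $\Xi'$ can be treated as a continuous variable given $y'$.

\begin{theorem}\label{thm:density}
There are $c_1>0$ and an event $\mathcal G$ for $A_n$, with $\P(\mathcal G^c)\le Ce^{-c_1n}$, such that the following holds. Let $\sigma=e^{-c_2n}$, where $c_2>0$ is any sufficiently small constant. Then on $\mathcal G$, for every $N$ as above and every open $\mathcal S\subset\R^{N\times d}\times\R^m$,
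\[
\P\big((\Xi',y')\in\mathcal S\mid A_n\big)\le C\omega_N\sum_{\Xi_0\in\mathbb Z^{N\times d}}e^{-c\|\Xi_0\|^2}\sup_y\vol\{\Xi\in\Xi_0+[0,1]^{N\times d}:(\Xi,y)\in\mathcal S\}.
\]
\end{theorem}

\subsection{Estimating the characteristic function}
Let $\phi(T,\theta)=\E_Xe^{i\langle T,\Xi\rangle+i\langle\theta,y\rangle}$. Regard $X$ as a vector in $\R^{nd}$ and write
\[
\langle T,\Xi\rangle=\langle t,X\rangle,\qquad\langle\theta,y\rangle+\operatorname{tr}\M=\langle X,\M X\rangle=\sum_{a\notin N}\langle\xi_a,\mathbf f(\mu_a)\xi_a\rangle.
\]
Here $\M$ is symmetric, and $\mathbf f=(f_{pq})$ is a symmetric $d\times d$ array of elements of $\mathcal F$. We have $\|t\|=\|T\|$, $\M t=0$ and $\|\M\|\le\|\theta\|$. Moreover some entry $f$ of $\mathbf f$ has $\|f\|_N\ge\|\theta\|/(2d)$.

\begin{lemma}\label{lem:fourier}
There are $c_1>0$ and an event $\mathcal G$ with $\P(\mathcal G^c)\le Ce^{-c_1n}$ on which, for every $N$ as above and all $\|T\|,\|\theta\|\le e^{c_1n}$,
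\[
|\phi(T,\theta)|\le e^{-c\|T\|^2}\det(I+c\M^2)^{-1/4}+Ce^{-c_1n}.
\]
If $N$ is flat, then $\det(I+c\M^2)^{-1/4}\le C(1+n^{-\eta}\|\theta\|)^{-4m}$.
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$, put $b=X-X'$, and let $g$ be an independent standard Gaussian $n\times d$ matrix. Let $F$ be spanned by the columns of $X+X'$ and $g$. Conditionally on $X,X',g$, apply Theorem \ref{thm:structure}, with $k+2d^2$ in place of $k$, to $F$ and each column of $b$.

Let $\mathcal B$ be the event that one of these conclusions fails, or that $\|X+X'\|+\|g\|>n$. Then $\P(\mathcal B)\le Ce^{-cn}$. Let $\mathcal G$ be the event that $\|A_n\|_\op\le K\sqrt n$ and $\P(\mathcal B\mid A_n)\le e^{-cn/2}$. By Markov's inequality $\mathcal G^c$ is exponentially unlikely. Fix $A_n\in\mathcal G$.

Let $Y$ be $X+X'$ or $g$, with columns $Y^q$. The columns of $t$ and $\M Y$ lie in the span of the vectors $v_a$ ($a\in N$) and $(h_l)_NY^q$. We check that this span is admissible. For $f\in\mathcal F$ write $xf(x)=(Sf)(x)+c_f$, with $Sf\in\mathcal F$ and $c_f\in\R$. On numerators $S$ is multiplication by $x$ modulo $\prod_j(x-E_j)^2$, so its eigenvalues are the $E_j$. With $H=n^{-1/2}A_n$ we have $nHv_a=\mu_av_a$ and
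\[
nHf_NY^q=(Sf)_NY^q-c_f\sum_{a\in N}\langle v_a,Y^q\rangle v_a+c_fY^q.
\]
The last term is in $F$. The matrix required in Definition \ref{def:adm} is therefore block triangular, with eigenvalues $\mu_a/n$ and $E_j/n$, all of modulus at most $2K$.

If $c_1$ is small, the vectors below have norms within the range of Theorem \ref{thm:structure}. Fact \ref{fact:sym} and the orthogonality of $t$ and $\M Y$ give
\[
|\phi(T,\theta)|^2\le e^{-\alpha\|T\|^2}\,\E e^{-\alpha\|\M(X+X')\|^2}+Ce^{-cn}.
\]
The same tools give
\begin{align*}
\E e^{-\alpha\|\M(X+X')\|^2}&=\E e^{i\sqrt{2\alpha}\langle\M g,X+X'\rangle}\le\E_g\big|\E_Xe^{i\sqrt{2\alpha}\langle\M g,X\rangle}\big|^2\\
&\le\E_ge^{-2\alpha^2\|\M g\|^2}+Ce^{-cn}=\det(I+4\alpha^2\M^2)^{-1/2}+Ce^{-cn}.
\end{align*}
This proves the first assertion.

For the second, let $f$ be the entry of $\mathbf f$ chosen above. Then $\det(I+c\M^2)\ge\prod_{a\notin N}(1+cf(\mu_a)^2)$. Expand the product and keep the terms with $8m$ distinct indices. Summing over one index at a time and using \eqref{eq:flat}, we get the lower bound $(cn^{-2\eta}\|f\|_N^2)^{8m}/(8m)!$.
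\end{proof}

At low frequencies we need a finer comparison, which comes from Stein's method.

\begin{lemma}\label{lem:stein}
If $N$ is flat, then
\[
|\phi(T,\theta)-e^{-\|T\|^2/2}\phi(0,\theta)|\le Cn^{-1/20}(1+\|T\|+\|\theta\|)^3.
\]
\end{lemma}

\begin{proof}
For $s\in[0,1]$ put $G=e^{is\langle t,X\rangle+i\langle\theta,y\rangle}$ and $\psi(s)=\E G$. Taylor expansion at zero gives, for a smooth function $u$,
\[
|\E\zeta u(\zeta)-\E u'(\zeta)|\le\E\Big[(|\zeta|+|\zeta|^3)\sup_{|x|\le|\zeta|}|u''(x)|\Big].
\]
We have $|\partial_e^2G|\le2|\M_{ee}|+|st_e+2(\M X)_e|^2$. Applying the inequality in the coordinate $X_e$ therefore gives $|\E X_eG-\E\partial_eG|\le C(t_e^2+(\M^2)_{ee}+|\M_{ee}|)$. Since $\M t=0$, we have $\sum_et_e\partial_eG=is\|T\|^2G$. As $\psi'(s)=i\sum_et_e\E X_eG$, it follows that
\[
|\psi'(s)+s\|T\|^2\psi(s)|\le C\|t\|_\infty\Big(\|T\|^2+\|\theta\|^2+\sum_e|\M_{ee}|\Big).
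\]
Here $\|t\|_\infty\le Cn^{-0.49}\|T\|$. The last sum is at most the trace norm of $\M$, which is at most $Cn^{0.43}\|\theta\|$ by \eqref{eq:flat}. Multiply by $e^{(s^2-1)\|T\|^2/2}\le1$ and integrate over $s$.
\end{proof}

\subsection{From Fourier decay to small ball bounds}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Let $p$ be the density of $(\Xi',y')$, and put $\nu_T(y)=\int e^{i\langle T,\Xi\rangle}p(\Xi,y)\,d\Xi$ and $\ell=2d|N|+2$. We first prove
\begin{equation}\label{eq:nu}
\|\nu_T\|_{L^1}\le C\omega_N^2(1+\|T\|)^{-\ell}.
\end{equation}
The Gaussian noise alone gives $\|\nu_T\|_{L^1}\le e^{-\sigma^2\|T\|^2/2}$. This settles the range $\|T\|\ge\sigma^{-2}$. It also settles $\|T\|\le n$ when $N$ is not flat, since then $\omega_N^2=n^\ell$.

We have $|\nu_T|\le\nu_0$, and $\P(\|y'\|>R)\le Ce^{-cR}$ by Hanson--Wright. Fourier inversion in $y$ therefore gives, for $R\ge1$,
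\begin{equation}\label{eq:inversion}
\|\nu_T\|_{L^1}\le Ce^{-cR}+CR^m\int|\phi(T,\theta)|e^{-\sigma^2\|\theta\|^2/2}\,d\theta.
\end{equation}
Let $\|T\|\le\sigma^{-2}$ and let $c_2$ be small. The region $\|\theta\|>e^{c_1n}$ and the additive error in Lemma \ref{lem:fourier} contribute at most $Ce^{-c_1n/2}\le C\sigma^{2(m+\ell)}$ to the integral. The main term contributes at most $C\sigma^{-m}e^{-c\|T\|^2}$ in general, and at most $Cn^{\eta m}e^{-c\|T\|^2}$ if $N$ is flat. Taking $R=\|T\|$ proves \eqref{eq:nu} for $\|T\|\ge n$ in general, and for $\|T\|\ge\log n$ if $N$ is flat.

It remains to treat flat $N$ and $\|T\|\le\log n$. Apply the argument of \eqref{eq:inversion} to $\nu_T-e^{-(1+\sigma^2)\|T\|^2/2}\nu_0$, with $R=n^\eta$. Use Lemma \ref{lem:stein} for $\|\theta\|\le n^{2\eta}$ and Lemma \ref{lem:fourier} elsewhere. The $L^1$ norm of this difference is at most
\[
Ce^{-cn^\eta}+Cn^{\eta m}\big(n^{2\eta m+6\eta-1/20}+n^{-2\eta m}+e^{-c_1n/2}\big)\le Cn^{-c}.
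\]
Thus $\|\nu_T\|_{L^1}\le e^{-\|T\|^2/2}+Cn^{-c}$, which completes the proof of \eqref{eq:nu}.

Now fix $\Xi_0$, put $\chi(\Xi)=e^{-\|\Xi-\Xi_0\|^2/2}$, and define $\tilde\nu_T$ like $\nu_T$ with $\chi p$ in place of $p$. Since $\Xi'$ is subGaussian, $\|\tilde\nu_T\|_{L^1}\le\E\chi(\Xi')\le Ce^{-c\|\Xi_0\|^2}$. Since $\chi(\Xi)=\E_ge^{i\langle g,\Xi-\Xi_0\rangle}$ for a standard Gaussian $g$, we also have
\[
\|\tilde\nu_T\|_{L^1}\le\E_g\|\nu_{T+g}\|_{L^1}\le C\omega_N^2(1+\|T\|)^{-\ell}.
\]
The geometric mean of the two bounds is integrable in $T$, because $\ell/2>d|N|$. Fourier inversion in $\Xi$ gives
\[
\int\sup_\Xi\chi(\Xi)p(\Xi,y)\,dy\le\int\|\tilde\nu_T\|_{L^1}\,dT\le C\omega_Ne^{-c\|\Xi_0\|^2}.
\]
Finally $\chi\ge c$ on $\Xi_0+[0,1]^{N\times d}$, and we sum over these cubes.
\end{proof}

\section{A volume estimate with level repulsion}\label{sec:volume}

This section is deterministic. Consider $\R^d\oplus\R^{k_1}\oplus\R^{k_2}$, with $k_1\ge d$ and $k_2\ge0$ fixed. For $\Xi\in\R^{k_1\times d}$ define the symmetric operator $\hat\Xi(z,w,w')=(\Xi^Tw,\Xi z,0)$.

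\begin{lemma}\label{lem:volume}
Fix $C_3\ge1$, and let $\delta,\kappa\in(0,1]$. Let $Q_1,\dots,Q_d$ be symmetric operators with $\|Q_i-Q_j\|_\op\le s_{ij}$. Let $\mathcal T$ be the set of $\Xi\in\Xi_0+[0,1]^{k_1\times d}$ for which there are $u_j=(z_j,w_j,w_j')$, $j\le d$, with
\[
\|u_j\|\le C_3,\qquad\|(Q_j+\hat\Xi)u_j\|\le C_3\delta,\qquad\sigma_{\min}(Z)\sigma_{\min}(W)\ge\kappa,
\]
where $Z=(z_1,\dots,z_d)$ and $W=(w_1,\dots,w_d)$. Then
\[
\vol(\mathcal T)\le C\kappa^{-d(d+1)/2}\,\delta^d\prod_{i<j}\min(1,s_{ij}+\delta),
\]
where $C$ depends only on $d,k_1,k_2,C_3$.
\end{lemma}

We use three standard facts about semialgebraic sets \cite[Chapters 3, 6 and 7]{vdD}.
\begin{enumerate}
\item The projection of a semialgebraic set onto its image has a semialgebraic section.
\item A semialgebraic map is $C^1$ on an open subset of its domain whose complement in the domain is Lebesgue null.
\item The members of a semialgebraic family have a uniformly bounded number of connected components.
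\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:volume}]
By (1), choose the $u_j$ as semialgebraic functions of $\Xi$ and of the parameters $Q_j,\delta,\kappa,\Xi_0$. Put $r_j=\delta^{-1}(Q_j+\hat\Xi)u_j$, and consider the bounded map
\[
\Phi(\Xi)=(\Xi-\Xi_0,u_1,\dots,u_d,r_1,\dots,r_d).
\]
By (2) it is $C^1$ on an open set $\mathcal T'$ of full measure in $\mathcal T$. Let $\Phi_I$ consist of any $k_1d$ coordinates of $\Phi$. A point where $\det D\Phi_I\ne0$ is isolated in its fiber, so by (3) each fiber contains at most $C$ such points. The area formula gives $\int_{\mathcal T'}|\det D\Phi_I|\le C$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:area}
\int_{\mathcal T'}\det(D\Phi^TD\Phi)^{1/2}\,d\Xi\le C.
\end{equation}

We now bound the integrand from below. For a tangent vector $\dot\Xi$ and $i\le j$, put $\ell_{ij}(\dot\Xi)=\langle w_i,\dot\Xi z_j\rangle+\langle w_j,\dot\Xi z_i\rangle$. Differentiate $(Q_j+\hat\Xi)u_j=\delta r_j$ and pair with $u_i$. By symmetry of the operators,
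\[
\ell_{ij}(\dot\Xi)=\delta\langle u_i,\dot r_j\rangle-\langle\delta r_i+(Q_j-Q_i)u_i,\dot u_j\rangle.
\]
Also $|\ell_{ij}(\dot\Xi)|\le C\|\dot\Xi\|\le C\|D\Phi\,\dot\Xi\|$. Hence
\[
|\ell_{ij}(\dot\Xi)|\le Cm_{ij}\|D\Phi\,\dot\Xi\|,\qquad m_{ii}=\delta,\quad m_{ij}=\min(1,s_{ij}+\delta)\ \ (i<j).
\]
Let $\Omega$ be the linear map $(\ell_{ij})_{i\le j}$, and let $\mathsf m=\operatorname{diag}(m_{ij})_{i\le j}$. We have shown that $D\Phi^TD\Phi\succeq c(I+\Omega^T\mathsf m^{-2}\Omega)$, so
\[
\det(D\Phi^TD\Phi)\ge c\det(I+\mathsf m^{-1}\Omega\Omega^T\mathsf m^{-1})\ge c\det(\Omega\Omega^T)\prod_{i\le j}m_{ij}^{-2}.
\]
The adjoint $\Omega^T$ sends $a=(a_{ij})_{i\le j}$ to $WSZ^T$, where $S$ is symmetric with $S_{ij}=a_{ij}$ for $i<j$ and $S_{ii}=2a_{ii}$. Since $\|WSZ^T\|\ge\kappa\|a\|$, we get $\det(\Omega\Omega^T)\ge\kappa^{d(d+1)}$. Substituting in \eqref{eq:area} proves the lemma.
\end{proof}

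\section{Reduction to one scale and completion of the proof}\label{sec:proof}

It is convenient to prove Theorem \ref{thm:main} for
\[
A_{n+d}=\begin{pmatrix}A'&X^T\\X&A_n\end{pmatrix},
\]
whose blocks $A',X,A_n$ are independent. Fix $\sigma=e^{-c_2n}$ as in Theorem \ref{thm:density}, with $dc_2\le c_1$, and put $\delta=\sigma^{1/2}$.

Let $\mathcal O$ be the following event: $\|A_{n+d}\|_\op\le K\sqrt{n+d}$, every orthonormal $d$-frame of eigenvectors of $A_{n+d}$ is $\rho$-spread, and $A_{n+d}$ and all its $n\times n$ principal submatrices have $\gap\ge\delta^{1/10}$. This event is invariant under permutations of the coordinates. Lemmas \ref{lem:spread} and \ref{lem:gap} give $\P(\mathcal O^c)\le Ce^{-cn}$.

\begin{proposition}\label{prop:cell}
For $E\in[-2Kn,2Kn]^d$, let $\mathcal H_E$ be the event that $\sqrt nA_{n+d}$ has eigenvalues $e_1,\dots,e_d$, with distinct indices, such that $|e_j-E_j|\le\delta$. Then
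\[
\P(\mathcal H_E\cap\mathcal O)\le CV(E)+Ce^{-c_1n},\qquad V(E):=\delta^d\prod_{i<j}\min(1,|E_i-E_j|+\delta).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: choosing the removed rows.} This is a $d$-row version of the averaging in \cite{RV1}. On $\mathcal H_E\cap\mathcal O$, let $U$ be the orthonormal frame of eigenvectors for $e_1,\dots,e_d$. Given fewer than $d$ rows of $\sqrt nU$, take a unit $\theta$ orthogonal to them. At least $\rho n/2$ rows have norm at most $C$ and inner product with $\theta$ of modulus at least $\rho/2$. Choosing rows one at a time, we find at least $cn^d$ ordered $d$-tuples of rows that form a matrix $Z$ with
\begin{equation}\label{eq:Z}
\|Z\|\le C,\qquad\sigma_{\min}(Z)\ge c.
\end{equation}
By exchangeability we may require this of the first $d$ rows, at the cost of a constant factor.

The event $\mathcal G^c$ then contributes $Ce^{-c_1n}$. So we fix $A'$ and $A_n\in\mathcal G$ with $\gap(A_n)\ge\delta^{1/10}$. Write the eigenvectors as $(z_j/\sqrt n,w_j)$. The eigenvector equations become
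\begin{equation}\label{eq:Q}
Q(e_j)\binom{z_j}{w_j}=0,\qquad Q(x):=\begin{pmatrix}n^{-1/2}A'-(x/n)I_d&X^T\\X&\sqrt nA_n-xI_n\end{pmatrix}.
\end{equation}
Let $\mathcal E$ be the set of $X$ with $\|X\|\le n$ for which such orthonormal eigenvectors exist, with $|e_j-E_j|\le\delta$ and with $Z=(z_1,\dots,z_d)$ satisfying \eqref{eq:Z}. We must bound $\P_X(\mathcal E)$.

\emph{Step 2: choosing the near set.} Let $W=(\langle v_a,w_j\rangle)_{a,j}$, with rows $W_a$. Then $W^TW=I-Z^TZ/n\succeq I/2$, and \eqref{eq:Q} gives
\begin{equation}\label{eq:W}
(\mu_a-e_j)W_{aj}=-\langle\xi_a,z_j\rangle.
\end{equation}
Let $r$ be the largest index with $\|W_r\|^2\ge r^{-3/2}/12$. Since $\sum_aa^{-3/2}<3$, this index exists and $W_{[r]}^TW_{[r]}\succeq I/4$. By Cauchy--Binet, some $S\subset[r]$ of size $d$ has $|\det W_S|\ge(4r)^{-d/2}$. As $\|W\|_\op\le1$, it follows that
\begin{equation}\label{eq:WS}
\sigma_{\min}(W_S)\ge(4r)^{-d/2}.
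\end{equation}
Let $\mathcal E_{r,S}$ be the part of $\mathcal E$ on which the pair $(r,S)$ arises, and fix this pair.

Adding to $S\cup\{r\}$ the indices nearest to the $E_j$ gives a near set $N_0$ of size at most $2d+1$. In the regular case let $N\supset N_0$ be the flat set of Lemma \ref{lem:flat}. Otherwise let $N=N_0$, so that $\omega_N\le n^{D/2}$. In both cases $N$ does not depend on $X$. Put $\Theta=L(1+\|\Xi(X)\|)$, with $L$ from Lemma \ref{lem:crowd}. We claim that for $X\in\mathcal E_{r,S}$,
\begin{equation}\label{eq:losses}
r\le C\Theta^4,\qquad\omega_N\le C\Theta^C+n^{D/2}\mathbf 1_{\mathcal R^c}.
\end{equation}

The first bound is trivial if $r\le4L$. Otherwise $\Delta_r-\delta\ge r/(2L)$, and \eqref{eq:W} gives $\|\xi_r\|\ge cr^{1/4}/L$, as required.

The second bound needs proof only if $\mathcal R$ holds and some $|E_j|>2n+n^{2/3}$. Then $|\mu_a-e_j|\ge n^{2/3}/2$ for all $a$, so \eqref{eq:W} and \eqref{eq:WS} give $\|\Xi(X)\|\ge cn^{2/3}r^{-d/2}$. Hence $n^{2/3}\le C\Theta^{2d+1}$, which proves the claim.

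\emph{Step 3: the volume of a section.} Let $\mathcal S$ be the open $n\sigma$-neighborhood of $\{(\Xi(X),y(X)):X\in\mathcal E_{r,S}\}$. The Gaussian noise is independent of $X$ and has norm below $n\sigma$ with probability at least $1/2$. Therefore
\begin{equation}\label{eq:noise}
\P_X(\mathcal E_{r,S})\le2\,\P((\Xi',y')\in\mathcal S).
\end{equation}
We claim that every section $\{\Xi:(\Xi,y)\in\mathcal S\}$ has volume at most $Cr^{d^2(d+1)/4}V(E)$ in each unit cube.

Fix $y$ with nonempty section, and fix $X^0\in\mathcal E_{r,S}$ with $\|y(X^0)-y\|<n\sigma$. For each point $\Xi^*$ of the section there is $X\in\mathcal E_{r,S}$, with its data $e_j,z_j,w_j$, such that
\begin{equation}\label{eq:close}
\|\Xi^*-\Xi(X)\|\le n\delta^2,\qquad\|X^Tf_NX-(X^0)^Tf_NX^0\|\le Cn\delta^2\|f\|_N\quad(f\in\mathcal F).
\end{equation}
Let $X^*$ be the matrix whose rows in the basis $(v_a)$ are those of $\Xi^*$ for $a\in N$ and those of $X^0$ for $a\notin N$. Let $Q^*(x)$ be $Q(x)$ with $X^*$ in place of $X$. We construct approximate null vectors of $Q^*(E_j)$.

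The functions $g_j(x)=(x-E_j)^{-2}$ and $f_j(x)=(x-E_j)^{-1}+(e_j-E_j)g_j(x)$ belong to $\mathcal F$. For $a\notin N$ we have $|\mu_a-E_j|\ge\delta^{1/10}/2$. Hence $\|f_j\|_N+\|g_j\|_N\le C\sqrt n\,\delta^{-1/5}$, and for $a\notin N$,
\begin{equation}\label{eq:taylor}
|1-(\mu_a-e_j)f_j(\mu_a)|=\frac{(e_j-E_j)^2}{(\mu_a-E_j)^2}\le C\delta^{9/5},\qquad\Big|f_j(\mu_a)-\frac1{\mu_a-e_j}\Big|\le C\delta^{17/10}.
\end{equation}
Split $\R^n$ according to $a\in N$ and $a\notin N$, and define
\[
u_j=\big(z_j,\ (W_{aj})_{a\in N},\ -(f_j)_NX^0z_j\big).
\]
We estimate the three blocks of $Q^*(e_j)u_j$. The third is $O(n\delta^{9/5})$ by \eqref{eq:taylor}. The second is $(\Xi^*-\Xi(X))z_j$ by \eqref{eq:W}. For the first, subtract the first block of \eqref{eq:Q} and use \eqref{eq:W} and \eqref{eq:taylor}. What remains is
\[
(\Xi^*-\Xi(X))^T(W_{aj})_{a\in N}+\big(X^T(f_j)_NX-(X^0)^T(f_j)_NX^0\big)z_j+O(n^2\delta^{17/10}).
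\]
By \eqref{eq:close}, $\|Q^*(e_j)u_j\|\le Cn^2\delta^{17/10}\le\delta$.

On $\{\mu_a:a\notin N\}$ we have $f_j^2\le4g_j\le16(x-e_j)^{-2}$. So \eqref{eq:close} and \eqref{eq:W} give
\[
\|(f_j)_NX^0z_j\|^2\le4\langle Xz_j,(g_j)_NXz_j\rangle+1\le16\|w_j\|^2+1\le17.
\]
Thus $\|u_j\|\le C$. Since $\|Q^*(x)-Q^*(x')\|_\op\le|x-x'|$, it follows that $\|Q^*(E_j)u_j\|\le C\delta$.

The third blocks of the $u_j$ lie in $\mathcal V=\operatorname{span}\{f_NX^0z:f\in\mathcal F,\ z\in\R^d\}$. This space has dimension at most $2d^2$ and does not depend on $\Xi^*$. The compression of $Q^*(E_j)$ to $\R^d\oplus\R^N\oplus\mathcal V$ has the form $Q_j+\hat\Xi^*$, where $Q_j$ does not depend on $\Xi^*$ and $\|Q_i-Q_j\|_\op\le|E_i-E_j|$. By \eqref{eq:Z} and \eqref{eq:WS}, Lemma \ref{lem:volume} applies with $\kappa=cr^{-d/2}$. This proves the claim.

\emph{Step 4: summation.} If the cube at $\Xi_0$ meets a section of $\mathcal S$, then some $X\in\mathcal E_{r,S}$ has $\Theta\le CL(1+\|\Xi_0\|)$. For such a cube, \eqref{eq:losses} gives
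\[
\omega_N\,r^{d^2(d+1)/4}\le Cr^{-d-2}L^C(1+\|\Xi_0\|)^C(1+n^{D/2}\mathbf 1_{\mathcal R^c}).
\]
Combine this with \eqref{eq:noise}, Step 3 and Theorem \ref{thm:density}, and sum over $\Xi_0$:
\[
\P_X(\mathcal E_{r,S})\le Cr^{-d-2}L^C(1+n^{D/2}\mathbf 1_{\mathcal R^c})\,V(E).
\]
For each $r$ there are at most $r^d$ sets $S$, so $\P_X(\mathcal E)\le CL^C(1+n^{D/2}\mathbf 1_{\mathcal R^c})V(E)$. By Cauchy--Schwarz, Lemma \ref{lem:crowd} and $\P(\mathcal R^c)\le Cn^{-D}$, the expectation of this bound is at most $CV(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We count tuples for $A_{n+d}$. The event $\mathcal O^c$ contributes at most $(n+d)^d\P(\mathcal O^c)\le Ce^{-cn}$ to $\E\mathcal N$. On $\mathcal O$, the $j$-th eigenvalue of a counted tuple, multiplied by $\sqrt n$, lies in
\[
I_j=[\sqrt n\lambda_j-\delta_j,\sqrt n\lambda_j+\delta_j]\cap[-2Kn,2Kn].
\]
Cover $I_j$ by at most $1+\min(\delta_j,2Kn)/\delta$ intervals of half-length $\delta$ with centers in $I_j$. On $\mathcal O$ each of these contains at most one eigenvalue of $\sqrt nA_{n+d}$. Summing Proposition \ref{prop:cell} over the tuples $E$ of centers gives
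\[
\E[\mathcal N;\mathcal O]\le C\sum_EV(E)+(Cn/\delta)^de^{-c_1n}.
\]
The last term is exponentially small, because $\delta^{-d}\le e^{c_1n/2}$. If some $\delta_j<\delta$, then the sum is at most $Cn^{d-1}\delta$, which is also exponentially small. Otherwise there are at most $\prod_j(2\delta_j/\delta)$ tuples $E$, and each satisfies
\[
|E_i-E_j|+\delta\le\sqrt n|\lambda_i-\lambda_j|+2(\delta_i+\delta_j).
\]
This gives \eqref{eq:main}.
\end{proof}

\end{document}
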